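\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\usepackage[hidelinks]{hyperref}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\numberwithin{equation}{section}

\begin{document}

\title{\bf Nonperturbative Fluctuation Bounds on Transport}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Thermal fluctuations are expected to limit how weakly a many-body system can dissipate. These limits are usually estimated at one loop within the hydrodynamic effective theory. We derive an exact inequality that bounds the linewidth of a conserved density from below by a static correlator. For classical fluids it gives the fluctuation bound on the equilibration time, up to a logarithm, with no loop expansion. For one-dimensional lattice systems with a product equilibrium state and a nonlinear current, it bounds the linewidth by the Kardar--Parisi--Zhang scale $|k|^{3/2}$. Adding causality, we prove that their Green--Kubo integral diverges, with exponent at least $2-\sqrt3$. The proofs use neither noise nor ergodicity. They apply to chaotic quantum circuits, and they show that the thermal conductivity and viscosity of a Fermi--Pasta--Ulam--Tsingou chain are never both finite.
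\end{abstract}

\section{Introduction}

The goal of this paper is to bound transport from below, starting from microscopic equations of motion. Delacr\'etaz's lectures \cite{Lectures} present two kinds of UV/IR constraints on hydrodynamics. Causality bounds diffusivities from above \cite{HHM,HSSW}, and such bounds have recently been sharpened \cite{Gavassino,Serantes}. Fluctuations give a bound in the other direction: hydrodynamics cannot emerge before its own loop corrections are small \cite{Fluct}. In one dimension, when the velocity of a mode depends on the density, these corrections grow with time. Diffusion is then expected to give way to Kardar--Parisi--Zhang (KPZ) scaling \cite{FNS,Spohn,DG}.

The fluctuation arguments assume the effective field theory (EFT) and expand in its interactions. We will replace them by exact statements. The physical picture is simple. In a region of size $\ell$ the density fluctuates by $\ell^{-d/2}$, which shifts the local velocity and dephases a wave of that size at a rate $\ell^{-1-d/2}$. We show that no dynamics in the classes below can avoid this rate. The relevant observable is the mean linewidth
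\begin{equation}\label{Gamma}
\Gamma(k)=\int |\omega-vk|\,S(k,d\omega)\,,
\end{equation}
where $S$ is the dynamic structure factor, normalized to unit weight, and $v$ is the velocity of the mode. There are three results.
\begin{enumerate}
\item In a classical fluid in $d\geq2$, with particle mass $m$ and density $n$, shear modes obey
\begin{equation}
\max_{|k|\leq\Lambda}\Gamma_\perp(k)\geq c_d\sqrt{\frac{T}{mn}}\;\Lambda^{1+d/2}
\end{equation}
for all $\Lambda$ up to a cutoff set by static quantities. The constant $c_d>0$ depends only on $d$.
\item On a one-dimensional lattice with a product equilibrium state, let $j(n)$ be the equilibrium current, $\chi$ the charge variance per site, and $\lambda=\sqrt\chi\,|j''(n)|$. Then
\begin{equation}\label{introKPZ}
\limsup_{k\to0}\frac{\Gamma(k)}{|k|^{3/2}}\geq0.24\,\lambda\,.
\end{equation}
The exponent and the dependence on $\lambda$ are those predicted by KPZ scaling.
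\item If $\lambda\neq0$, the Green--Kubo integral up to time $t$ is not $O(t^\alpha)$ for any $\alpha<2-\sqrt3\approx0.268$. For every Fermi--Pasta--Ulam--Tsingou (FPUT) chain with a confining polynomial potential, at every temperature and pressure, the same holds for the sum of the thermal conductivity and the viscosity.
\end{enumerate}

\paragraph{Earlier work:} One-loop lower bounds on viscosity and on the equilibration time were given in \cite{KMR,Fluct}. Ref.~\cite{QMD} bounds the equilibration time by a different route, using analyticity in time.

The closest rigorous work projects the current on quadratic charges, an idea of Prosen \cite{Prosen} developed by Doyon \cite{Doyon}. We use this idea in Sec.~\ref{sec_GK}. Combined with a Lieb--Robinson bound, it has so far given a \emph{finite} lower bound, of order $\lambda^2/v_{\rm LR}$ \cite{Doyon,AD}. Doyon also obtained divergence and the KPZ exponent, but under unproven assumptions on dynamical three-point functions. Ref.~\cite{AD} describes a proof of divergence as out of reach, and Ref.~\cite{KO} gives a similar assessment of deterministic anharmonic chains.

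Superdiffusion has been proved for stochastic models, by methods that rely on the noise. The resolvent method gives the exponent $1/4$ \cite{LQSY,BG}, and $1/3$ is known for asymmetric exclusion \cite{QV,BS}. We know of no earlier unconditional proof for non-integrable deterministic dynamics.

Two of our tools are borrowed. The contraction property in Sec.~\ref{sec_exact} is the defining property of Dirichlet forms \cite{BD,AHK}. The doubling of scales in Sec.~\ref{ssec_double} is similar in spirit to the multiscale argument of \cite{GJ}.

\paragraph{Structure:} Sec.~\ref{sec_exact} derives the basic inequality, and Sec.~\ref{sec_fluid} applies it to fluids. Secs.~\ref{sec_KPZ} and \ref{sec_GK} treat one dimension, with examples in Sec.~\ref{sec_apply}. Sec.~\ref{sec_open} lists what remains unproven.

\section{Warm-up: an exact bound on linewidths}\label{sec_exact}

Consider a stationary state, with inner product $\langle A,B\rangle=\langle A^\dagger B\rangle$ and norm $\|A\|$. The system is either classical, or quantum with all observables of interest commuting with the density matrix $\rho$. Time evolution $U_tA=A(t)$ is unitary for this inner product. Let $\cL=\partial_tU_t|_{t=0}$ in continuous time and $\cL=U_1-1$ in discrete time, and define
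\begin{equation}
\cE(A)=\langle A,|\cL|A\rangle\,.
\end{equation}
This is the first absolute frequency moment of the autocorrelation function of $A$. It can be written in real time using the elementary identities
\begin{equation}
|\omega|=\frac1\pi\int_0^\infty\frac{dt}{t^2}\,|e^{i\omega t}-1|^2\,,\qquad
|e^{i\omega}-1|=\frac1\pi\sum_{t\geq1}\frac{|e^{i\omega t}-1|^2}{t^2-\frac14}\,.
\end{equation}
By the spectral theorem, in continuous and discrete time respectively,
\begin{equation}\label{Etime}
\cE(A)=\frac1\pi\int_0^\infty\frac{dt}{t^2}\,\|U_tA-A\|^2\,,\qquad
\cE(A)=\frac1\pi\sum_{t\geq1}\frac{\|U_tA-A\|^2}{t^2-\frac14}\,.
\end{equation}

Now let $F$ be a real function with $|F'|\leq1$. For Hermitian $X$ and $Y$,
\begin{equation}\label{Lip}
\|F(X)-F(Y)\|\leq\|X-Y\|\,.
\end{equation}
Classically this holds pointwise. In the quantum case, let $\Pi_a$ and $\Pi'_b$ be the spectral projectors of $X$ and $Y$. The square of the left side is $\sum_{a,b}(F(a)-F(b))^2\Tr(\rho\,\Pi_a\Pi_b')$. The weights are non-negative because $\rho$ commutes with both projectors, and \eqref{Lip} follows.

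Since $U_tF(u)=F(U_tu)$, Eqs.~\eqref{Etime} and \eqref{Lip} give $\cE(F(u))\leq\cE(u)$ for Hermitian $u$. The Cauchy--Schwarz inequality in frequency space gives $|\langle\cL A,B\rangle|^2\leq\cE(A)\cE(B)$. Together they yield
\begin{equation}\label{master}
\boxed{\ \big|\langle\cL A,F(u)\rangle\big|\leq\sqrt{\cE(A)\,\cE(u)}\ }
\end{equation}
The left side is fixed by the equation of motion and the equilibrium state. When $A$ and $u$ are smeared densities, it measures the nonlinear dependence of the current on the density. The right side involves only two-point functions. The choice $F(u)=u^2$ would instead have required a dynamical four-point function; bounding the slope of $F$ removes that need.

\paragraph{Quantum systems at any temperature:} We record a version that does not require observables to commute with $\rho$, although we will not use it below. Let $p_a$ be the Boltzmann weights of a finite system, and for Hermitian $A$ set
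\begin{equation}
\cE(A)=\sum_{a,b}|p_a-p_b|\,|A_{ab}|^2=\frac1\pi\int d\omega\,|\operatorname{Im}G^R_{AA}(\omega)|\,.
\end{equation}
Then $\cE(u)=\int_0^\infty ds\,\Tr|[\Pi_s,u]|^2$, where $\Pi_s$ projects on $p_a>s$. Evaluating each trace in the eigenbasis of $u$ shows that $\cE(F(u))\leq\cE(u)$. Cauchy--Schwarz then gives $|\langle[A,F(u)]\rangle|\leq\sqrt{\cE(A)\cE(u)}$.

\section{Fluctuation bound for fluids}\label{sec_fluid}

\subsection{Linewidth of shear modes}

Consider $N$ classical particles of mass $m$ in a periodic box of side $L$ in $d\geq2$, with any smooth translation-invariant potential. The state is canonical, with temperature $T$ and density $n=N/L^d$. For $k\neq0$ and a complex unit vector $e\perp k$, the shear mode is $\mathcal P=\sum_ae\cdot p_a\,e^{-ikx_a}$. Its variance is $NmT$. Let $\Gamma_\perp(k)$ be its linewidth \eqref{Gamma} with $v=0$, maximized over $e$. The only information we need about the interactions is the static structure factor,
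\begin{equation}
S_*=\max\Big\{1,\ \max_{0<|k|\leq3\Lambda}\frac1N\Big\langle\Big|\sum_ae^{-ikx_a}\Big|^2\Big\rangle\Big\}\,.
\end{equation}

\paragraph{Theorem 1.} \emph{There is a constant $c_d>0$, depending only on $d$, such that if $\Lambda L\geq1/c_d$ and $S_*\Lambda^d\leq c_d\,n$, then}
\begin{equation}\label{thm1}
\Gamma_*\equiv\max_{0<|k|\leq\Lambda}\Gamma_\perp(k)\geq c_d\sqrt{\frac T{mn}}\;\Lambda^{1+d/2}\,.
\end{equation}

To prove this, take real divergence-free vector fields $f,g$ of unit $L^2$ norm, with Fourier support in $0<|k|\leq\Lambda$. Set $A=\sum_af(x_a)\cdot p_a$ and $u=\sum_ag(x_a)\cdot p_a$. Different wavevectors are orthogonal, so
\begin{equation}\label{Efluid}
\cE(A),\ \cE(u)\leq nmT\,\Gamma_*\,.
\end{equation}

We now compute the left side of \eqref{master}. Integrating by parts in phase space gives $\langle\dot A\,F(u)\rangle=T\langle\{A,u\}F'(u)\rangle$. The Poisson bracket is $\sum_ap_a\cdot[(g\cdot\nabla)f-(f\cdot\nabla)g](x_a)$. A second integration by parts, in the Gaussian momenta, gives
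\begin{equation}
\langle\dot A\,F(u)\rangle=mT^2\langle XF''(u)\rangle\,,\qquad
X=\sum_ah(x_a)\,,\qquad h=g\cdot[(g\cdot\nabla)f-(f\cdot\nabla)g]\,.
\end{equation}
Choose $F(u)=-\theta^{-1}\cos\theta u$ with $\theta=(nmT)^{-1/2}$. The momentum average of $F''(u)$ is $\theta e^{-Y/2n}$, where $Y=\sum_a|g(x_a)|^2\geq0$ has mean $n$. Jensen's inequality gives $\langle e^{-Y/2n}\rangle\geq e^{-1/2}$. We also have
\begin{equation}
\operatorname{Var}X\leq nS_*\|h\|_2^2\,,\qquad
\operatorname{Var}e^{-Y/2n}\leq\frac{\operatorname{Var}Y}{4n^2}\leq\frac{S_*\|g\|_4^4}{4n}\,.
\end{equation}
These bound the covariance of $X$ and $e^{-Y/2n}$. If $\int h>0$, Eqs.~\eqref{master} and \eqref{Efluid} therefore give
\begin{equation}\label{fluidexplicit}
\Gamma_*\geq\sqrt{\frac T{mn}}\left[e^{-1/2}\int h-\frac{S_*}{2n}\|h\|_2\,\|g\|_4^2\right].
\end{equation}

It remains to choose the fields. We first work on $\mathbb R^d$ with $\Lambda=1$, and normalize at the end. Let $g=(\partial_2\psi,-\partial_1\psi,0,\ldots)$, with
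\begin{equation}
\psi=\xi(\epsilon x)\,[\cos(x_1/4)+\cos(x_2/8)]\,.
\end{equation}
Here $\xi$ is a real Schwartz function with compact Fourier support and $\xi(0)=1$. At $\epsilon=0$ the field $W=(g\cdot\nabla)g$ has nonzero curl, because the two wavenumbers differ. This stays true for small $\epsilon>0$, and $g$ then has Fourier support in $|k|\leq\frac12$. Take $f=\nabla^2W-\nabla(\nabla\cdot W)$. Both fields are divergence-free, so
\begin{equation}
\int h=-\int f\cdot W=\frac12\int\sum_{i,j}(\partial_iW_j-\partial_jW_i)^2>0\,.
\end{equation}
Now rescale $x\to\Lambda x$, periodize and normalize. As $\Lambda L\to\infty$, the quantities $\Lambda^{-1-d/2}\int h$ and $\Lambda^{-1-3d/2}\|h\|_2\|g\|_4^2$ tend to positive constants that depend only on $d$. The second term in \eqref{fluidexplicit} is thus at most half the first when $S_*\Lambda^d/n$ is small enough. This proves \eqref{thm1}.

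\subsection{Viscosity and the equilibration time}

Let $C_\perp(k,t)$ be the real part of the normalized shear correlator. Suppose that modes with $|k|\leq\Lambda$ relax no faster than diffusion with kinematic viscosity $\nu$:
\begin{equation}\label{nu}
1-C_\perp(k,t)\leq\nu k^2t\qquad\text{for all }t>0\,.
\end{equation}
The hydrodynamic form $C_\perp=e^{-\nu k^2t}$ has this property. We also have $1-C_\perp\leq\min(2,\frac12c_\infty^2k^2t^2)$, where $c_\infty^2$ is the maximum over these modes of the static quantity $\langle|\dot{\mathcal P}|^2\rangle/(NmTk^2)$. Inserting the smallest of the three bounds in \eqref{Etime} gives
\begin{equation}
\Gamma_*\leq\frac4\pi\,\nu\Lambda^2\,\mathsf L\,,\qquad
\mathsf L=1+\max\Big(0,\log\frac{c_\infty}{\nu\Lambda}\Big)\,.
\end{equation}
For every $\Lambda$ allowed by Theorem 1, it follows that
\begin{equation}
\nu\,\mathsf L\geq\frac{\pi c_d}4\sqrt{\frac{T\Lambda^{d-2}}{mn}}\,.
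\end{equation}
In $d>2$, this bounds the relaxation time $\tau_{\rm eq}=1/(\nu\Lambda^2)$ of the shortest mode in the hydrodynamic window:
\begin{equation}\label{taueq}
\tau_{\rm eq}\geq\frac1\nu\left(\frac{\pi^2c_d^2}{16}\,\frac{T}{mn\,\nu^2\,\mathsf L^2}\right)^{2/(d-2)}.
\end{equation}
Up to the logarithm and the numerical factor, this is the one-loop bound for fluids, Eq.~(28) of \cite{Fluct}, with the momentum susceptibility $sT$ replaced by $mn$. Here it holds for arbitrarily strong interactions, and the EFT has not been assumed.

\section{Inevitability of superdiffusion I: Linewidths}\label{sec_KPZ}

\subsection{Setup}

We turn to infinite chains, in continuous or discrete time. In a classical chain, local observables are polynomials in on-site variables, all of whose moments are finite. In a quantum chain, the sites are finite-dimensional, the state is $\rho\propto e^{\mu Q}$ for an on-site charge $Q$, and local observables are operators of finite support that commute with $Q$. Time evolution preserves products of observables and commutes with translations. We write $a_x$ for the translate of $a$, and make three assumptions.
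\begin{itemize}
\item[(A1)] The state is stationary, translation invariant, and a product over sites.
\item[(A2)] There is an on-site Hermitian density with $\langle q_x\rangle=0$ and $\langle q_x^2\rangle=1$. It obeys $\cL q_x=j_x-j_{x+1}$, with $j$ local and Hermitian. We subtract a constant so that $\langle j\rangle=0$.
\item[(A3)] For each local $a$ and all $\epsilon,M>0$, there is a constant $K_a$ with the following property. Whenever $R\geq(1+|t|)^{1+\epsilon}$, the observable $a(t)$ lies within distance $K_aR^{-M}$, in the norm $\|\cdot\|$, of one supported in $[-R,R]$.
\end{itemize}
Assumption (A3) is a weak form of a light cone. All three are verified for the models of Sec.~\ref{sec_apply}. Other conserved charges are allowed. From now on, $\lesssim$ denotes inequality up to a constant independent of $t$, $k$ and the smearing length $\ell$.

Call a local Hermitian observable $a$ \emph{subtracted} if $\langle a\rangle=0$ and $\sum_x\langle a\,q_x\rangle=0$. Its coupling to two densities is
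\begin{equation}
G_a=\sum_{x,y}\langle a\,q_xq_y\rangle\,,
\end{equation}
which is a finite sum by (A1). The velocity is $v=\sum_x\langle j\,q_x\rangle$, and the current $J=j-vq$ is subtracted. We define $\lambda=|G_J|$. If $\rho\propto e^{\mu Q}$, differentiating twice in $\mu$ gives $\lambda=\sqrt\chi\,|j''(n)|$ in terms of the unnormalized charge and current.

The correlator $C(x,t)=\langle q_x(t)q_0\rangle$ is real and sums to one. By Bochner's theorem, $\sum_xe^{-ikx}C(x,t)=\int e^{-i\omega t}S(k,d\omega)$ for a probability measure $S$. We define $\Gamma(k)$ for all real $k$ by \eqref{Gamma}; in discrete time, $|\omega-vk|$ is replaced by $|e^{i(\omega-vk)}-1|$. It is useful to introduce a $k$-dependent width $\sigma\geq0$,
\begin{equation}\label{sigma}
\sigma(t,k)^2=\frac2{k^2}\sum_xC(x,t)\big[1-\cos k(x-vt)\big]
=\frac1{k^2}\int\big|e^{-i(\omega-vk)t}-1\big|^2S(k,d\omega)\,,
\end{equation}
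extended to $k=0$ by continuity. The second form shows that
\begin{equation}\label{subadd}
\sigma(t+t',k)\leq\sigma(t,k)+\sigma(t',k)\,,\qquad|k|\,\sigma(t,k)\leq2\,.
\end{equation}
By (A3), $|C(x,t)|\lesssim|x|^{-M}$ for $|x|>1+(1+|t|)^{1+\epsilon}$. The first form of \eqref{sigma} then gives a constant $\sigma_0$ with $\sigma(t,k)\leq\sigma_0$ for $|t|\leq1$. Hence $\sigma(t,k)\leq\sigma_0t$ for positive integer $t$. Finally, (A2) implies $\Gamma(k)\lesssim|k|$.

\subsection{Smeared densities and their static overlap}

Let $g$ be real, smooth and compactly supported, with $\int g^2=1$. For real $y$, set
\begin{equation}
u_y=\sum_xg_\ell(x-y)\,q_x\,,\qquad g_\ell(x)=\ell^{-1/2}g(x/\ell)\,.
\end{equation}
To follow the mode at a velocity that need not be an integer, we average over $y$. Consider families $X_y$ such that $X_{y+1}$ is the lattice translate of $X_y$, with squared norm $\int_0^1dy\,\|X_y\|^2$. The comoving evolution $(U_tX)_y=X_{y+vt}(t)$ is unitary on these families and commutes with taking functions. Sec.~\ref{sec_exact} therefore applies to it, and in this section $\cL$ and $\cE$ now refer to this evolution. The sum over sites and the average over $y$ combine into an integral over the real line, so that
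\begin{gather}
\int_0^1dy\,\|u_{y+vt}(t)-u_y\|^2=\int\frac{dk}{2\pi}\,|\hat g_\ell(k)|^2\,k^2\sigma(t,k)^2\,,\label{increment}\\
\cE(u)=\Gamma[g_\ell]\equiv\int\frac{dk}{2\pi}\,|\hat g_\ell(k)|^2\,\Gamma(k)\,.
\end{gather}

We need one static computation. Let $a$ be subtracted, let $F$ have bounded first, second and third derivatives, and let $Z$ be a standard Gaussian variable. Then, uniformly in $x$ and $y$,
\begin{equation}\label{static}
\langle a_xF(u_y)\rangle=\frac{G_a}{2\ell}\;g\Big(\frac{x-y}\ell\Big)^2\,\mathbb E F''(Z)+o(1/\ell)\,,
\end{equation}
and the left side vanishes unless $|x-y|\lesssim\ell$.

To see this, split $u_y=u'+u''$, where $u'$ collects the sites in the support of $a_x$. All the $q_x$ commute, so we may Taylor expand in $u'$. By (A1) the averages factorize:
\begin{equation}
\langle a_xF(u_y)\rangle=\langle a_x\rangle\langle F(u'')\rangle+\langle a_xu'\rangle\langle F'(u'')\rangle+\tfrac12\langle a_xu'^2\rangle\langle F''(u'')\rangle+O(\ell^{-3/2})\,.
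\end{equation}
The first term vanishes. Across the support of $a_x$, the function $g_\ell$ varies by $O(\ell^{-3/2})$. Since $a$ is subtracted, the second term is $O(\ell^{-3/2})$. For the same reason, $\langle a_xu'^2\rangle=G_a\,g_\ell(x-y)^2+O(\ell^{-2})$. Finally, $u''$ converges in distribution to $Z$ by Lyapunov's central limit theorem, uniformly in $x$ and $y$. This establishes \eqref{static}.

\subsection{The KPZ scale as a lower bound}

\paragraph{Theorem 2.} \emph{Assume (A1)--(A3). For real $f,g\in C_c^\infty(\mathbb R)$ with $\int g^2=1$,}
\begin{equation}\label{thm2}
\liminf_{\ell\to\infty}\ \ell^{3/2}\sqrt{\Gamma[f_\ell]\,\Gamma[g_\ell]}\ \geq\ \frac\lambda{\sqrt{2\pi}}\,\Big|\int f'g^2\Big|\,.
\end{equation}

For the proof, take $A_y=\sum_xf_\ell(x-y)q_x$. Use (A2), sum by parts, and Taylor expand $f$. In both continuous and discrete time the result is
\begin{equation}
(\cL A)_y=\ell^{-3/2}\sum_xf'\Big(\frac{x-y}\ell\Big)J_x+r_y\,.
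\end{equation}
The remainder $r_y$ is a sum of $O(\ell)$ terms $q_x$ and $j_x$, with coefficients $O(\ell^{-5/2})$. These terms have zero mean and finite-range correlations, so $\|r_y\|\lesssim\ell^{-2}$. Since $\|F(u_y)\|\lesssim1$, Eq.~\eqref{static} gives
\begin{equation}
\ell^{3/2}\langle\cL A,F(u)\rangle\ \longrightarrow\ \tfrac12\,G_J\;\mathbb EF''(Z)\int f'g^2\,.
\end{equation}
Insert this in \eqref{master}, with $F(u)=\sqrt{u^2+\epsilon^2}$. As $\epsilon\to0$, we have $\mathbb EF''(Z)=\mathbb E[ZF'(Z)]\to\sqrt{2/\pi}$. This proves \eqref{thm2}.

\paragraph{Dynamic exponent:} Suppose that $\mathcal A=\limsup_{k\to0}\Gamma(k)/|k|^{3/2}$ is finite. Since $\Gamma(k)\lesssim|k|$, we then have $\Gamma(k)\lesssim|k|^{3/2}$ for all $k$. Dominated convergence gives
\begin{equation}
\mathcal A\,\sqrt{I_fI_g}\geq\frac\lambda{\sqrt{2\pi}}\Big|\int f'g^2\Big|\,,\qquad I_f=\int\frac{dk}{2\pi}\,|\hat f|^2|k|^{3/2}\,.
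\end{equation}
By approximation this extends to $g=\pi^{-1/4}e^{-x^2/2}$ and $f=xe^{-x^2}$. For these functions $|\int f'g^2|=2^{-3/2}$. In terms of Euler's function $\Gamma_{\rm E}$, we have $I_g=\Gamma_{\rm E}(\frac54)/\sqrt\pi$ and $I_f=2^{-3/4}\Gamma_{\rm E}(\frac94)$. Therefore $\mathcal A\geq0.24\,\lambda$, which is \eqref{introKPZ}. In particular, if $\lambda\neq0$ and $\Gamma(k)\sim|k|^z$, then $z\leq3/2$.

\paragraph{Spreading in real space:} Let $w(t)^2=\sum_x(x-vt)^2|C(x,t)|$, so that $\sigma(t,k)\leq w(t)$. Split \eqref{Etime} at an integer time $\tau$ and use \eqref{subadd}. With a numerical constant $c_1$,
\begin{equation}
\Gamma(k)\leq c_1k^2\sum_{t=1}^\tau\frac{w(t)^2}{t^2}+\frac{c_1}\tau+O(k^2)\,,
\end{equation}
where the last term is uniform in $\tau$. For $\lambda\neq0$, apply \eqref{thm2} with a fixed pair $f,g$ and $\ell=(\epsilon\lambda\tau)^{2/3}$. For a small numerical $\epsilon$, the term $c_1/\tau$ accounts for at most half of the bound. Hence there is a numerical constant $c_2>0$ such that, for all large $\tau$,
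\begin{equation}\label{width}
\sum_{t=1}^\tau\frac{w(t)^2}{t^2}\geq c_2\,\lambda^{4/3}\tau^{1/3}\,.
\end{equation}
In this averaged sense, correlations spread at least as fast as $(\lambda t)^{2/3}$.

\section{Inevitability of superdiffusion II: Green--Kubo integrals}\label{sec_GK}

Theorem 2 does not yet imply that a transport coefficient diverges. The Green--Kubo formula measures the signed second moment of $C(x,t)$, in which cancellations could occur. We now use causality to control this moment directly.

Total currents are described by the form $\langle A,B\rangle_\Sigma=\sum_x\langle A_x^\dagger B\rangle_c$, where $c$ denotes the connected correlator. By (A1) and (A3), the sum converges for all observables used below. The form is positive semidefinite, because it is a covariance per unit length. It is invariant under time evolution, and under a lattice translation of either argument. For a local Hermitian $a$ with zero mean, let $Y_a(t)=\int_0^ta(s)\,ds$, or $\sum_{s=0}^{t-1}a(s)$ in discrete time. The running Green--Kubo integral is
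\begin{equation}
D_a(t)=\frac1{2t}\|Y_a(t)\|_\Sigma^2\,.
\end{equation}
In continuous time it equals $\int_0^t(1-s/t)\langle a(s),a\rangle_\Sigma\,ds$, so it stays bounded if the usual Green--Kubo integral converges. Its growth exponent is
\begin{equation}
\alpha_a=\inf\{\alpha\geq0:\ D_a(t)=O(t^\alpha)\}\in[0,1]\,.
\end{equation}

We also need the Einstein relation. In Fourier space (A2) integrates to $q_k(t)=q_k+(1-e^{ik})Y_{j,k}(t)$, so that $e^{ivkt}q_k(t)-q_k=-ik\,Y_{J,k}(t)+O(k^2)$. Taking the variance per unit length and sending $k\to0$ gives
\begin{equation}\label{Einstein}
\sigma(t,0)^2=2tD_J(t)\,.
\end{equation}

\paragraph{Theorem 3.} \emph{Assume (A1)--(A3), and let $a$ be subtracted with $G_a\neq0$. Then}
\begin{equation}\label{thm3}
\alpha_a\geq\frac{1-\alpha_J}{3-\alpha_J}\,.
\end{equation}
\emph{In particular, $\lambda\neq0$ implies $\alpha_J\geq2-\sqrt3$.}

\medskip
The last statement is the case $a=J$, where \eqref{thm3} reads $\alpha_J^2-4\alpha_J+1\leq0$. The idea of the proof is that a small $D_J$ makes nonlinear functions of the density long-lived. Their overlap with $a$ then forces $D_a$ to be large.

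Suppose that \eqref{thm3} fails. Then there are $\alpha,\gamma\in(0,1)$ such that, for $t\geq1$,
\begin{equation}\label{contra}
D_a(t)\lesssim t^\alpha\,,\qquad D_J(t)\lesssim t^\gamma\,,\qquad\alpha<\frac{1-\gamma}{3-\gamma}\,.
\end{equation}
We reach a contradiction in three steps. Throughout, $\delta\in(0,1)$ is a small fixed number, and constants may depend on it.

\subsection{Causality extends the bound to nonzero wavenumber}

We first show that, for positive integer $t$,
\begin{equation}\label{step1}
\sigma(t,k)^2\lesssim t^{1+\gamma}\qquad\text{when }|k|\leq t^{-1-\delta}\,.
\end{equation}
Fix a time horizon $\tau$. Let $K$ be $\sigma_0^2$ plus the supremum of $\sigma(t,k)^2/t^{1+\gamma}$ over this region, restricted to $t\leq\tau$. It is finite because $\sigma\leq\sigma_0t$. We will bound $K$ independently of $\tau$; the implicit constants below depend on neither.

Set $b=(1-\gamma)/(1+\delta)<1$. For $t\leq\tau$ and all real $k$,
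\begin{equation}\label{allk}
\sigma(t,k)^2\leq8K\big(t^{1+\gamma}+t^2|k|^b\big)\,.
\end{equation}
This is immediate for $|k|\leq t^{-1-\delta}$, and it follows from $\sigma\leq\sigma_0t$ for $|k|>1$. In between, divide $t$ into at most $2t/s$ integer pieces of length at most $s=\lfloor|k|^{-1/(1+\delta)}\rfloor$. Each piece lies in the region that defines $K$. Subadditivity then gives $\sigma^2\leq4Kt^2s^{\gamma-1}\leq8Kt^2|k|^b$.

Next we use the fact that $\sigma^2$ is nearly band-limited as a function of $k$. From \eqref{sigma},
\begin{equation}
\sigma(t,k)^2=\int dz\,e^{ikz}m_t(z)\,,\qquad m_t(z)=\sum_xC(x,t)\max\big(|x-vt|-|z|,0\big)\,.
\end{equation}
Let $\epsilon=\delta(1-b)/2$ and $R=t^{1+\epsilon}$. Assumption (A3), applied with $\epsilon/2$, gives $\int_{|z|>R}|m_t|\lesssim1$. Choose a Schwartz function $\varphi$ whose Fourier transform equals one on $[-1,1]$. Then, uniformly in $t$ and $k$,
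\begin{equation}
\sigma(t,k)^2=\int dp\;\varphi(Rk-p)\,\sigma(t,p/R)^2+O(1)\,.
\end{equation}
Subtract the same identity at $k=0$. For $|k|\leq t^{-1-\delta}$ we have $R|k|\leq t^{\epsilon-\delta}\leq1$, and therefore $|\varphi(Rk-p)-\varphi(-p)|\lesssim R|k|\,(1+|p|)^{-3}$. Using \eqref{allk}, \eqref{Einstein} and \eqref{contra},
\begin{equation}
\sigma(t,k)^2\lesssim t^{1+\gamma}+K\,t^{\epsilon-\delta}\big(t^{1+\gamma}+t^2R^{-b}\big)\lesssim t^{1+\gamma}\big(1+Kt^{-\epsilon}\big)\,.
\end{equation}
In the last step we used $t^2R^{-b}\leq t^{2-b}=t^{1+\gamma+b\delta}$.

Beyond a time $t_*$ independent of $\tau$, the total coefficient of $Kt^{1+\gamma}$ is below $\frac12$. For $t\leq t_*$ we use $\sigma\leq\sigma_0t$. Thus $K\leq\text{const}+K/2$, which proves \eqref{step1}.

\subsection{A long-lived nonlinear observable}

Take $g$ supported in $[-1,1]$ and $F(u)=-\cos u$, and define
\begin{equation}
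B=\int_0^1dy\,F(u_y)\,.
\end{equation}
This observable is bounded and supported on $O(\ell)$ sites. Together with \eqref{static}, this gives
\begin{equation}\label{Bstatic}
\|B\|_\Sigma\lesssim\ell^{1/2}\,,\qquad\lim_{\ell\to\infty}\langle a,B\rangle_\Sigma=\tfrac12e^{-1/2}G_a\neq0\,.
\end{equation}
Let $t_0=\lfloor\ell^{1-\delta}\rfloor$. We claim that, for positive integer $t$,
\begin{equation}\label{step2}
\|B(t)-B\|_\Sigma\lesssim\ell^{-1/2}\max\big\{t^{(1+\gamma)/2},\ t\,t_0^{(\gamma-1)/2}\big\}\,.
\end{equation}

Consider first $t\leq t_0$. Lattice translations are invisible to $\|\cdot\|_\Sigma$, so the interval of $y$ may be shifted by any real amount. We can therefore replace $B(t)-B$ by
\begin{equation}
\Delta=\int_0^1dy\,\big[F(u_{y+vt}(t))-F(u_y)\big]\,.
\end{equation}
By \eqref{Lip}, $\|\Delta\|^2$ is bounded by \eqref{increment}. For $|k|\leq\ell^{-1+\delta^2}$ the estimate \eqref{step1} applies. The remaining wavenumbers contribute less than any power of $1/\ell$, because $\hat g$ decays rapidly and $|k|\sigma\leq2$. Hence $\|\Delta\|^2\lesssim t^{1+\gamma}/\ell^2$.

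To pass to $\|\Delta\|_\Sigma$, note that for large $\ell$ the sum $u_{y+vt}(t)$ involves only $q_x(t)$ with $|x|\leq2\ell$. For $R\geq4\ell$, use (A3) with $\epsilon<\delta$ to approximate each of these within distance $R/2$ of $x$. By \eqref{Lip}, $\Delta$ then lies within $\varepsilon_R\lesssim\ell^{1/2}R^{-M}$ of an observable supported in $[-R,R]$. For $|x|>2R$, (A1) gives $|\langle\Delta_x\Delta\rangle_c|\leq2\|\Delta\|\varepsilon_R+\varepsilon_R^2$. For the $O(\ell)$ nearer translates we use $|\langle\Delta_x\Delta\rangle_c|\leq\|\Delta\|^2$. Taking $M$ large and summing over $x$,
\begin{equation}
\|\Delta\|_\Sigma^2\lesssim\ell\,\|\Delta\|^2+\ell^{-10}\lesssim t^{1+\gamma}/\ell\,.
\end{equation}
This is \eqref{step2} for $t\leq t_0$. For $t>t_0$, divide $t$ into at most $2t/t_0$ pieces of length at most $t_0$, and use the triangle inequality.

In continuous time, the same argument with $\sigma\leq\sigma_0$ gives $\|B(t)-B\|_\Sigma\lesssim\ell^{-1/2}$ for $|t|\leq1$.

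\subsection{Doubling the averaging time}\label{ssec_double}

Finally, consider the time-averaged overlap
\begin{equation}
\phi(t)=\frac1t\langle Y_a(t),B\rangle_\Sigma\,.
\end{equation}
In discrete time $\phi(1)=\langle a,B\rangle_\Sigma$, and in continuous time the two differ by $O(\ell^{-1/2})$. By \eqref{Bstatic}, $\phi(1)$ has a nonzero limit as $\ell\to\infty$.

The integral $Y_a(2t)$ is the sum of $Y_a(t)$ and its time translate by $t$. Invariance under time evolution therefore gives
\begin{equation}\label{double}
\phi(2t)-\phi(t)=\frac1{2t}\big\langle Y_a(t),\,B(-t)-B\big\rangle_\Sigma\,.
\end{equation}
The point of this identity is that both of its factors are small. By \eqref{contra}, $\|Y_a(t)\|_\Sigma/t\lesssim t^{(\alpha-1)/2}$, while $\|B(-t)-B\|_\Sigma=\|B(t)-B\|_\Sigma$ obeys \eqref{step2}. The product of these two bounds increases with $t$.

Let $\tau\geq t_0$ be a power of two. Sum \eqref{double} over $t=1,2,4,\ldots,\tau/2$, and bound $\phi(\tau)$ by Cauchy--Schwarz and \eqref{Bstatic}. This gives
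\begin{equation}\label{final}
|\phi(1)|\lesssim\ell^{1/2}\,\tau^{(\alpha-1)/2}+\ell^{-1/2}\,\tau^{(1+\alpha)/2}\,t_0^{(\gamma-1)/2}\,\log\tau\,.
\end{equation}
The last condition in \eqref{contra} is equivalent to the existence of a number $\theta$ with
\begin{equation}
\frac1{1-\alpha}<\theta<\frac{2-\gamma}{1+\alpha}\,.
\end{equation}
Choose $\tau\in[\ell^\theta,2\ell^\theta)$. The first term of \eqref{final} then vanishes as $\ell\to\infty$. The second is of order $\ell^{\,[\theta(1+\alpha)-1-(1-\delta)(1-\gamma)]/2}\log\ell$, which also vanishes if $\delta$ is small enough. Thus $\phi(1)\to0$. This contradiction proves Theorem 3.

\section{Applications}\label{sec_apply}

\subsection{Quantum circuits with a nonlinear current}

Consider a translation-invariant circuit of finite depth that conserves an on-site charge, with one unit cell counted as a site. The state $e^{\mu Q}$ satisfies (A1), local charge conservation is (A2), and the strict light cone gives (A3). Theorems 2 and 3 therefore prove superdiffusion whenever $j''(n)\neq0$, for every choice of gates.

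Sharipov, Duh, Kim and H\"ubner recently constructed chaotic circuits of this kind, and found KPZ scaling using fluctuating hydrodynamics and simulations \cite{SDKH}. Their qutrit circuits have $j(n)=\frac13(\sqrt{16+9n^2}-2)$, with $\chi=4/9$ at $\mu=0$. This gives $\lambda=1/2$. For the entire family we conclude that
\begin{equation}
\limsup_{k\to0}\frac{\Gamma(k)}{|k|^{3/2}}\geq0.12\,,\qquad\alpha_J\geq2-\sqrt3\,.
\end{equation}

\subsection{Anharmonic chains}

The FPUT chain has stretches $r_x$, momenta $p_x$ and energies $e_x=\frac12p_x^2+V(r_x)$, with
\begin{equation}\label{FPUT}
\dot r_x=p_{x+1}-p_x\,,\qquad\dot p_x=V'(r_x)-V'(r_{x-1})\,.
\end{equation}
Let $V$ be any polynomial of positive even degree with positive leading coefficient. The Gibbs state at temperature $T>0$ and pressure $P$ is the product of the weights $e^{-(e_x+Pr_x)/T}$. Appendix~\ref{app} verifies (A1) and (A3).

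To identify the sound mode, let $s_x=-V'(r_x)-P$. Integration by parts gives $\langle s\rangle=0$, $\langle sr\rangle=-T$ and $\langle se\rangle=TP$. Let $\bar s=P_r\,\delta r+P_e\,\delta e$ be the orthogonal projection of $s$ on the span of $\delta r=r-\langle r\rangle$ and $\delta e=e-\langle e\rangle$. It is nonzero because $\langle sr\rangle\neq0$. Its variance defines the speed of sound,
\begin{equation}
Tc_s^2=\langle\bar s^2\rangle=\langle s\bar s\rangle=T(PP_e-P_r)>0\,.
\end{equation}
The heat current and the viscous stress are
\begin{equation}
j^\kappa_x=p_x\,s_{x-1}\,,\qquad j_x^\zeta=s_{x-1}-\bar s_x\,.
\end{equation}
Their Green--Kubo integrals are the thermal conductivity $\kappa(t)=D_{j^\kappa}(t)/T^2$ and the viscosity $\zeta(t)=D_{j^\zeta}(t)/T$. Denote their growth exponents by $\alpha_\kappa$ and $\alpha_\zeta$.\footnote{Both currents are orthogonal to the total stretch, momentum and energy. The divergence below is therefore distinct from that of \cite{PC}, which comes from the convective term $Pp_x$ in the energy current.}

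By \eqref{FPUT}, the currents of $r$, $p$ and $e$ are $-p_x$, $s_{x-1}$ and $j_x^\kappa+Pp_x$. The current of $\bar s$ is thus $c_s^2p_x+P_ej_x^\kappa$. It follows that (A2) holds with
\begin{equation}
q=\frac{p+\bar s/c_s}{\sqrt{2T}}\,,\qquad v=c_s\,,\qquad J=\frac{j^\zeta+(P_e/c_s)\,j^\kappa}{\sqrt{2T}}\,.
\end{equation}
Theorem 2 applies to this mode, and is nontrivial whenever the self-coupling $G_J$ is nonzero.

The heat current requires no such condition. It is a product of two independent variables of zero mean, so it is subtracted, and
\begin{equation}
G_{j^\kappa}=2\langle pq\rangle\langle sq\rangle=c_sT\neq0\,.
\end{equation}
The triangle inequality gives $\alpha_J\leq\max(\alpha_\kappa,\alpha_\zeta)$, and the right side of \eqref{thm3} decreases with $\alpha_J$. Apply Theorem 3 to $a=j^\kappa$, treating the cases $\alpha_\kappa\geq\alpha_\zeta$ and $\alpha_\kappa<\alpha_\zeta$ separately. We obtain:

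\paragraph{Theorem 4.} \emph{For every such potential, temperature and pressure,}
\begin{equation}
\max(\alpha_\kappa,\alpha_\zeta)\geq2-\sqrt3\,,\qquad
\alpha_\kappa\geq\min\Big\{2-\sqrt3,\ \frac{1-\alpha_\zeta}{3-\alpha_\zeta}\Big\}\,.
\end{equation}

The first inequality shows that the two Green--Kubo coefficients of the chain are never both finite. The second shows that the thermal conductivity itself diverges with a positive exponent unless $\alpha_\zeta=1$. That exception would require the time-averaged stress correlation to decay more slowly than every power. Fluctuating hydrodynamics predicts $\alpha_\kappa=1/3$ for generic potentials and $1/2$ for even potentials at zero pressure \cite{Spohn}, in agreement with these bounds.

\section{Further bounds}\label{sec_open}

Several statements remain unproven. Our one-dimensional results are lower bounds. They do not establish the KPZ scaling function, and they do not exclude ballistic transport due to hidden charges. The Green--Kubo exponent is defined through a $\limsup$, and $2-\sqrt3$ falls short of the expected $1/3$. The loss occurs in \eqref{step2}, where only the triangle inequality is available for $t>t_0$. If $C(x,t)\geq0$, then $w(t)^2=2tD_J(t)$, and \eqref{width} already gives $1/3$. We have also not treated chains driven by reservoirs.

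In higher dimensions, the viscosity in \eqref{nu} must describe all modes below the cutoff. We have thus not bounded the dc viscosity alone, as the conjecture of \cite{KSS} would require. Nor have we covered the variant of the fluctuation bound in \cite{Lectures} whose vertex is the density dependence of the diffusivity, since that vertex is not a static overlap. Finally, the finite-temperature inequality at the end of Sec.~\ref{sec_exact} suggests a route to relativistic quantum field theories. Following it would require control of the ultraviolet part of the spectral integral.

\appendix
\section{Appendix: Light cone of the anharmonic chain}\label{app}

The infinite dynamics was constructed in \cite{LLL}, and nearly linear light cones for anharmonic lattices were obtained in \cite{BM}. We give a short proof of the form needed here, using the same kind of iteration.

Sample initial data from the product Gibbs measure. Let $X^N(t)$ be the solution of \eqref{FPUT} on the ring $\{-N,\ldots,N\}$, with these data. The ring flow preserves phase-space volume, total energy and total stretch, so it preserves the Gibbs measure. Fix $\epsilon>0$, suppose that $1+|t|\leq N^{1/(1+\epsilon)}$, and choose $\eta>0$ with $\eta\deg V<\epsilon/(1+\epsilon)$.

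For any coordinate $\xi$ and positive integer $m$,
\begin{equation}
\sup_{|s|\leq|t|}\xi(s)^{2m}\leq\xi(0)^{2m}+\int_{-|t|}^{|t|}ds\,\big|\partial_s\,\xi(s)^{2m}\big|\,.
\end{equation}
By stationarity, the expectation of the right side is $O(1+|t|)$, uniformly in $N$. Call a sample bad if some coordinate of $X^N$ or $X^{N+1}$ exceeds $N^\eta$ in magnitude during $|s|\leq|t|$. Markov's inequality and a union bound show that this has probability $O(N^{2-2m\eta})$, for every $m$.

For a good sample, let $d_n(s)$ be the largest difference between corresponding coordinates of $X^N$ and $X^{N+1}$ on the sites $|x|\leq n$. The equations of motion agree on $|x|<N$. For $n<N$ and $0\leq s\leq|t|$, therefore,
\begin{equation}
d_n(s)\leq\Omega\int_0^sds'\,d_{n+1}(s')\,,\qquad\Omega=O(N^{\eta\deg V})\,,
\end{equation}
and likewise for negative times. Iterating, and using $d_N\leq2N^\eta$,
\begin{equation}
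d_n(s)\leq2N^\eta\,\frac{(\Omega|t|)^{N-n}}{(N-n)!}\,.
\end{equation}
Since $\Omega|t|=o(N)$, this is exponentially small in $N$ for $n\leq N/2$.

Let $a$ be a local polynomial, and let $a^N(t)$ be its value along $X^N$. On good samples, $a^{N+1}(t)-a^N(t)$ is exponentially small. On bad samples we use Cauchy--Schwarz and stationarity. Altogether,
\begin{equation}\label{ring}
\|a^{N+1}(t)-a^N(t)\|\lesssim N^{-M}\qquad\text{for every }M\,.
\end{equation}

By the Borel--Cantelli lemma, $X^N$ converges almost surely, locally uniformly in time, to a solution of the infinite system. The limit has the Gibbs distribution at every time. The supremum bound above then shows that, on bounded time intervals, it almost surely grows more slowly than any power of $|x|$. The same iteration shows that solutions with this growth are unique. The limit is therefore a measure-preserving flow that commutes with translations, which gives (A1). Finally, $a^R(t)$ depends only on the sites in $[-R,R]$, so summing \eqref{ring} over $N\geq R$ gives (A3).

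\end{document}
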